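\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\HH}{{\cal H}}

\begin{document}

\title{Unbounded gradients for the Kuramoto--Sivashinsky equation\\ with bounded initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth bounded initial function on the real line for which the solution of the Kuramoto--Sivashinsky equation drops, at every large time $t$, by at least $c\log t$ across an interval of length $O((\log t)^{-1/3})$. Hence the gradient grows at least like $(\log t)^{4/3}$, and the equation has no bounded absorbing set in uniformly local spaces, even modulo Galilean transformations. We also treat generic and periodic initial functions.
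\end{abstract}

\section{Introduction}
We consider the Cauchy problem for the Kuramoto--Sivashinsky equation,
\begin{equation}
\left\{
\begin{array}{ll}
u_t+uu_x+u_{xx}+u_{xxxx}=0,\qquad & x\in\R,\ t>0,\vspace{3pt}\\
u(x,0)=\varphi(x), & x\in\R,
\end{array}
\right.
\label{KS}
\end{equation}
where $\varphi\in L^\infty(\R)$. This problem has a unique solution which is bounded on bounded time intervals (see Lemma~\ref{L:exist}).

Most of what is known about its large time behavior concerns $L$-periodic solutions with mean zero. They enter a ball of $L^2(0,L)$ whose radius is a power of $L$ (see \cite{NST}, \cite{CEES1}, \cite{BG} and \cite{GO}), and the exponent $5/6$ was recently obtained in \cite{IKX}. Local quantities are expected to obey bounds independent of $L$. This is true for periodic steady states \cite{M1}, and true up to powers of $\log L$ for space-time averages of $u_x^2$ (see \cite{O} and \cite{GJO}). The computations of Collet, Eckmann, Epstein and Stubbe \cite{CEES2} indicate a strip of analyticity independent of $L$.

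On the real line the corresponding property is the existence of an absorbing set in uniformly local spaces, as is known for the Ginzburg--Landau and Swift--Hohenberg equations \cite{MS}. The size of $u$ is not a suitable quantity here, because of the Galilean transformations
\begin{equation}
u(x,t)\mapsto a+u(x-at,t),\qquad a\in\R.
\label{Gal}
\end{equation}
Van Baalen and Eckmann \cite{BE} showed that oddness does not help, since arbitrarily large limits at $x=\pm\infty$ are preserved. Neither obstruction says anything about $u_x$. For $\varphi\in L^2(\R)$ a polylogarithmic upper bound of $\|u(t)\|_\infty$ is given in \cite{P}. As far as we know, the following problem has remained open.
\begin{itemize}
\item[(P)] Is there a constant $C$ such that $\limsup_{t\to\infty}\|u_x(t)\|_\infty\le C$ for all $\varphi\in L^\infty(\R)$? Is this upper limit at least finite?
\end{itemize}

We answer both questions in the negative. Let $BC^\infty$ denote the set of smooth functions which are bounded together with each of their derivatives. For $1\le r\le\infty$, set $\|f\|_{r,1}:=\sup_{x\in\R}\|f\|_{L^r(x-1,x+1)}$.

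\begin{theorem}
\label{T:main}
There exist $\varphi\in BC^\infty(\R)$ and positive constants $c_1$, $c_2$ such that the solution $u$ of \eqref{KS} has the following property. For any $t\ge2$ there are points $x_t<y_t$ with
\begin{equation}
y_t-x_t\le c_1(\log t)^{-\frac13},\qquad u(x_t,t)-u(y_t,t)\ge c_2\log t.
\label{main}
\end{equation}
\end{theorem}

The proof depends on our second result. It says that a strong shock keeps its natural width for arbitrarily long times, however much the incoming flow speeds up. Fix a smooth nonincreasing function $\theta$ on $(-\infty,0]$ with $\theta=1$ on $(-\infty,-1]$ and $\theta=0$ near $0$.

\begin{theorem}
\label{T:shock}
There exist positive constants $M_*$, $\kappa_*$ and $R_*$ with the following property. Let $T>0$, and let $w\in BC^\infty(\R\times[0,T])$ be a solution of the equation in \eqref{KS} such that
\begin{equation}
w\ge M_*,\qquad |\partial_x^jw|\le1\quad(j=1,2,3,4)\qquad\mbox{in}\quad\R\times[0,T].
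\label{w}
\end{equation}
Set $m(t):=w(0,t)$. Let $u$ be the solution of \eqref{KS}, where $\varphi$ is odd and $\varphi(x)=\theta(\kappa_*m(0)^{1/3}x)w(x,0)$ for $x\le0$. Then $u(0,t)=0$ and
$$
\max\left\{u(x,t)\,:\,-R_*m(t)^{-\frac13}\le x\le0\right\}\ge\frac{m(t)}2,\qquad 0\le t\le T.
$$
\end{theorem}

Three comments are in order.
\begin{itemize}
\item[(i)] Property~\eqref{main} is invariant under \eqref{Gal}, and it does not follow from the growth of $\|u(t)\|_\infty$. Indeed, the solutions in Lemma~\ref{L:flow} become arbitrarily large while their gradients stay below $1$.
\item[(ii)] The exponent $1/3$ is that of the scaling $u\mapsto\mu^3u(\mu x,\mu^4t)$ of the equation $u_t+uu_x+u_{xxxx}=0$.
\item[(iii)] Steady shocks of large fixed height were constructed by Michelson \cite{M1}, who studied their stability in \cite{M2}. Theorem~\ref{T:shock} uses neither a profile nor spectral information, and $m(T)/m(0)$ may be arbitrarily large.
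\end{itemize}

The H\"older inequality turns \eqref{main} into the following statement.

\begin{corollary}
Let $u$ be as in Theorem~{\rm\ref{T:main}}. Then there exists $c>0$ such that
$$
\|u_x(t)\|_{r,1}\ge c(\log t)^{\frac43-\frac1{3r}}
$$
for all $1\le r\le\infty$ and all sufficiently large $t$. In particular, $\|u_x\|_{r,1}$ is unbounded on every absorbing set of \eqref{KS} in $L^\infty(\R)$.
\end{corollary}

Section~5 contains a periodic version. The period there depends on the time of observation, so our results do not decide the conjectures in which $t\to\infty$ with $L$ fixed. Moreover, our initial functions are bounded by an absolute constant but are not small.
\vspace{5pt}

Let us outline the proof of Theorem~\ref{T:main}. Slow modulations of a periodic steady state are described by a displacement $\psi$, which obeys an equation of second order in time, as observed by Frisch, She and Thual \cite{FST}. For steady states of small amplitude this equation is elliptic. The strain $\psi_y$ and the velocity $\psi_t$ then behave like conjugate harmonic functions, and the velocity can have a logarithmic peak while the strain stays small. We realize this by an exact solution $w$, add a large constant by \eqref{Gal}, and let $w$ collide with its mirror image. By Theorem~\ref{T:shock} the resulting shock is still thin when the peak arrives.

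In the construction of $w$ we use the change of variables familiar from modulational stability theory (see e.g.\ \cite{BJNRZ}), and a periodic version of the exponential Fourier weights used by Duchon and Robert \cite{DR} for vortex sheets. The proof of Theorem~\ref{T:shock} combines a background function as in \cite{NST} with a convective weight as in \cite{S}. Our weight also depends on the primitive of the solution. The idea of testing the energy inequality with a function of the primitive is due to De Lellis, Otto and Westdickenberg \cite{DOW}.
\vspace{5pt}

Section~2 deals with the solvability of \eqref{KS} and with the spectrum of small steady states. Theorems~\ref{T:shock} and \ref{T:main} are proved in Sections~3 and 4, respectively. Section~5 is devoted to generic and periodic initial functions.

\section{Preliminaries}
We begin with the solvability of \eqref{KS}. As in \cite{IS}, we use a uniformly local energy with a free radius, and absorb the nonlinear term as long as the energy is small relative to that radius.

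\begin{lemma}
\label{L:exist}
For any $\varphi\in L^\infty(\R)$, problem~\eqref{KS} has a unique mild solution $u$ which is bounded on bounded time intervals, and $u$ is smooth for $t>0$. Let $\tilde u$ be the solution with the initial function $\tilde\varphi$, and let $\omega$ be a Lipschitz function on $\R$. Then
\begin{equation}
\|u(t)\|_\infty\le C,\qquad
\|e^\omega(u-\tilde u)(t)\|_\infty\le C\|e^\omega(\varphi-\tilde\varphi)\|_\infty,\qquad 0\le t\le T,
\label{local}
\end{equation}
where $C$ depends only on $T$ and on bounds for $\|\varphi\|_\infty$, $\|\tilde\varphi\|_\infty$ and $\|\omega'\|_\infty$.
\end{lemma}
{\bf Proof.}
For any $\nu>0$, the kernel $\Gamma$ of the linear part satisfies
\begin{equation}
|\partial_x^j\Gamma(x,t)|\le C_{j,\nu,T}\,t^{-\frac{j+1}4}\exp(-\nu|x|t^{-\frac14}),\qquad 0<t\le T.
\label{kernel}
\end{equation}
The contraction principle gives a unique local solution, which is smooth for $t>0$ and continues as long as it is bounded.

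Let $\rho\ge1$ and $f:=u\,{\rm sech}((x-x_0)/\rho)$, and set $\Psi(t):=\sup_{s\le t}\sup_{x_0}\|f(s)\|_2^2$. Integration by parts gives
$$
\frac d{dt}\|f\|_2^2+\|f_{xx}\|_2^2\le C\|f\|_2^2+\frac C\rho\int_\R|u|f^2\,dx.
$$
In particular $\Psi$ is continuous. By the Sobolev inequality on unit intervals, the last integral is at most $C\Psi^{1/2}(\|f\|_2^2+\|f_{xx}\|_2^2)$. Hence there is an absolute constant $c>0$ such that $\Psi(t)\le Ce^{Ct}\rho\|\varphi\|_\infty^2$ as long as $\Psi\le c\rho^2$. If $\rho$ is large, depending on $T$ and $\|\varphi\|_\infty$, then the latter condition persists for $t\le T$. Now \eqref{kernel} yields
$$
\|u(t)\|_\infty\le C\|\varphi\|_\infty+C\int_0^t(t-s)^{-\frac12}\Psi(s)\,ds\le C,
$$
so the solution is global. For bounded $\omega$, the second estimate in \eqref{local} follows from the integral equation for $u-\tilde u$, \eqref{kernel} and the Gronwall inequality. The general case follows by truncating $\omega$.
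$\Box$\vspace{5pt}

Next we turn to steady states. Set $\lambda_0(\eta):=\eta^2-\eta^4$. Bifurcation from a simple eigenvalue \cite{CR} gives odd $2\pi/k$-periodic steady states $U$, analytic in a small parameter $\alpha$, with
\begin{equation}
U(y)=2\alpha\sin ky-\frac{\alpha^2}6\sin2ky+O(\alpha^3),\qquad k=1-\frac{\alpha^2}{24}+O(\alpha^4).
\label{U}
\end{equation}
The coefficients are found by substitution, and changing the sign of $\alpha$ shifts $U$ by half a period. The linearized operator ${\cal L}z:=-(Uz)_y-z_{yy}-z_{yyyy}$ satisfies
\begin{equation}
{\cal L}1=-U',\qquad{\cal L}U'=0.
\label{Jordan}
\end{equation}
Let $U=\sum U_ne^{inky}$ and $\xi\in I:=[-k/2,k/2]$. On functions $\sum z_ne^{i(nk+\xi)y}$ the operator ${\cal L}$ acts as
$$
(L(\xi)z)_n=\lambda_0(nk+\xi)z_n-i(nk+\xi)\sum_lU_{n-l}z_l.
$$
Let $h^l$ be the space of sequences with $((1+|n|)^lz_n)\in\ell^2$. Then $L(\xi)$ is a sectorial operator in $\ell^2$ with domain $h^4$ and compact resolvent, and it is analytic in $(\xi,\alpha)$. From now on, $\gamma:=3/8$.

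\begin{lemma}
\label{L:spec}
Let $\alpha>0$ be sufficiently small.
\begin{itemize}
\item[{\rm(a)}] For $\xi\in I\setminus\{0\}$, no eigenvalue of $L(\xi)$ has real part $\gamma|\xi|$.
\item[{\rm(b)}] There exist $\xi_0$, $\nu>0$ and $c_*>1$ such that, for $|\xi|\le\xi_0$, the spectrum of $L(\xi)$ in $\{{\rm Re}\,\lambda\ge-\nu\}$ consists of two eigenvalues, counted with multiplicity,
$$
\lambda_\pm(\xi)=\pm c_*|\xi|+O(\xi^2),\qquad \pm{\rm Re}\,\lambda_\pm(\xi)\ge|\xi|.
$$
They are analytic on $[-\xi_0,0]$ and on $[0,\xi_0]$.
\end{itemize}
\end{lemma}
{\bf Proof.}
Since $U$ is odd, $L(\xi)$ and $L(-\xi)$ are similar, and it suffices to consider $\xi\ge0$. For $\alpha=0$ the eigenvalues are $\lambda_0(n+\xi)$. If $0<\xi<1/2$, then $\lambda_0(\xi)<\gamma\xi<\lambda_0(1-\xi)$ and the other eigenvalues are negative. It therefore remains to study neighborhoods, independent of $\alpha$, of $\xi=k/2$ and $\xi=0$. There we use the reduction to the total eigenspace of a group of eigenvalues (see \cite[Chapters~II and VII]{K}).

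Let $\xi=k/2-s$ with $s\ge0$ small. The reduced matrix for the modes $n=0,-1$ is
$$
\frac3{16}+\frac12\begin{pmatrix}-s&-\alpha\\-\alpha&s\end{pmatrix}+O(s^2+\alpha^2),
$$
with eigenvalues $\frac3{16}\pm\frac12\sqrt{s^2+\alpha^2}+O(s^2+\alpha^2)$. The rest of the spectrum has negative real part. Since $\gamma\xi=\frac3{16}-\frac38s+O(\alpha^2)$, assertion~(a) holds in this range.

Let $\xi$ be small. Three eigenvalues are close to $0$ and the others lie in $\{{\rm Re}\,\lambda<-1\}$. By \eqref{U}, the reduced matrix for the modes $n=1,0,-1$ is, up to terms of third order in $(\xi,\alpha)$,
\begin{equation}
\begin{pmatrix}
-2\xi-5\xi^2-\frac{\alpha^2}{12}&-\alpha(1+\xi)&\frac{\alpha^2}{12}\\
\alpha\xi&\xi^2&-\alpha\xi\\
\frac{\alpha^2}{12}&-\alpha(1-\xi)&2\xi-5\xi^2-\frac{\alpha^2}{12}
\end{pmatrix}.
\label{matrix}
\end{equation}
Here $-\alpha^2/12$ is the sum of $\lambda_0(k)$ and the contribution $-\alpha^2/6$ of the modes $n=\pm2$. Let $P(\lambda)=\lambda^3+a_2\lambda^2+a_1\lambda+a_0$ be the characteristic polynomial of the exact reduced matrix. Its coefficients are analytic and even in each of $\xi$ and $\alpha$. By \eqref{Jordan}, $a_1$ and $a_0$ are divisible by $\xi^2$. Hence \eqref{matrix} gives
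$$
a_2=\frac{\alpha^2}6+O(\xi^2+\alpha^4),\quad
\frac{a_1}{\xi^2}=-4+O(\xi^2+\alpha^2),\quad
\frac{a_0}{\xi^2}=-4\alpha^2+O(\xi^2+\alpha^4).
$$
With $\zeta:=\alpha^2/(6\xi+\alpha^2)\in(0,1)$ we obtain
$$
\frac{P(\xi\mu)}{\xi^2(\xi+\alpha^2/6)}=(1-\zeta)\mu(\mu^2-4)+\zeta(\mu^2-24)+O\big((\xi+\alpha^2)(1+|\mu|^2)\big).
$$
The main part has a root $\mu_1\in[2,\sqrt{24}]$ and equals
$$
(\mu-\mu_1)\,\mu\left[(1-\zeta)\mu+\zeta+(1-\zeta)\mu_1+\frac{24\zeta}{\mu_1\mu}\right].
$$
On the line ${\rm Re}\,\mu=\gamma$ the bracket has real part at least $1$, so the main part dominates the error. This proves (a).

Finally, fix $\alpha$. At $\xi=0$ the analytic function $\xi^{-2}P(\xi\mu)$ has the simple roots $\mu=\pm c_*$, where $c_*^2=24+O(\alpha^2)$, and the third root of $P$ is $-a_2<0$. The implicit function theorem gives (b).
$\Box$\vspace{5pt}

We fix $\alpha$ so that Lemma~\ref{L:spec} holds and $|U^{(j)}|\le1/2$ for $j=1,\dots,4$.

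\section{Proof of Theorem~\ref{T:shock}}
In this section $x\le0$, and integrals are over $(-\infty,0)$ unless indicated otherwise. We choose a large $K$, a large $A$, a small $\epsilon$ and a large $M_*$, in this order, and set $\kappa_*:=\epsilon/K$. Constants $C$ are absolute, $C_K$ depends only on $K$, and $C_A$ only on $K$ and $A$. By $o(1)$ we mean a quantity which tends to $0$ as $M_*\to\infty$, uniformly in $x$, $t$, $T$ and $w$.

By \eqref{w} we have $|m'|\le2m$, and $w=(1+o(1))m$ for $|x|\le\sqrt m$. Set
\begin{gather*}
b:=\epsilon m^{\frac13},\qquad\beta:=\frac bm,\qquad N:=10\log m,\qquad r:=\frac{b|x|}N,\\
\omega:=|x|+\frac{Nr}{1+r},\qquad s:=-\omega_x=1+\frac b{(1+r)^2},\qquad\sigma:=(\epsilon^3sw)^{\frac14}.
\end{gather*}
Then
\begin{equation}
\omega\ge\frac{b|x|}2\ \ \mbox{and}\ \ s\ge\frac b4\quad\mbox{if}\ \ r\le1,\qquad\quad
e^\omega\ge m^5e^{|x|}\quad\mbox{if}\ \ r\ge1.
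\label{om}
\end{equation}
Moreover,
\begin{equation}
\sigma\ge1,\qquad s+be^{-\omega}\le C\sigma,\qquad|s_x|+|\sigma_x|\le C\sigma^2,\qquad\omega_t=o(1)sw.
\label{sig}
\end{equation}
To see this, note that $|s_x|/s\le2b/(N(1+r))$ and $|\omega_t|\le20+Nr/(1+r)^2$. For $|x|\le\sqrt m$ we use $\sigma^4=(1+o(1))sb^3$, which gives $b(1+r)^{-1/2}\le C\sigma$. For $|x|\ge\sqrt m$ the functions $s$, $s_x$ and $\omega_t$ are bounded. The estimate of $be^{-\omega}$ follows from \eqref{om}.

Set $J:=[-K/b,0]$, $\vartheta:=\theta(bx/K)$ and
$$
g:=\vartheta w,\qquad v:=u-g,\qquad z:=u-w,\qquad Z:=\int_{-\infty}^xz\,dx'.
$$
By Lemma~\ref{L:exist} and interpolation, $z$ and its derivatives decay faster than any exponential as $x\to-\infty$. Since $u$ is odd, $v=v_{xx}=0$ at $x=0$. Furthermore, $v(\cdot,0)=0$ and
\begin{gather}
Z_t+\tfrac12(u^2-w^2)+z_x+z_{xxx}=0,\label{Z}\\
v_t+\left(\tfrac12v^2+gv\right)_x+v_{xx}+v_{xxxx}=-{\cal R},\label{v}
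\end{gather}
where ${\cal R}$ is supported in $J$ and ${\cal R}=\vartheta\vartheta_xw^2+O(b^4m)$. Thus
\begin{equation}
|{\cal R}|\le C(K^{-1}\vartheta+\epsilon^3)bm^2.
\label{R}
\end{equation}
Our aim is to show that
\begin{equation}
\int e^\omega v^2\,dx\le A\frac{m^2}b
\label{boot}
\end{equation}
holds on $[0,T]$. For $j=1,2$, define
$$
\Phi_j:=e^{j(\omega-\beta Z)},\qquad E_j:=\int\Phi_jv^2\,dx,\qquad D_j:=\int sw\,\Phi_jv^2\,dx.
$$

\begin{lemma}
\label{L:energy}
At any time at which \eqref{boot} holds, we have $\beta|Z|\le C_A$ and
\begin{equation}
E_j'\le-\frac18D_j+C_Km^3,\qquad j=1,2.
\label{E}
\end{equation}
\end{lemma}
{\bf Proof.}
By \eqref{om} we have $\int e^{-\omega}dx\le C/b$. Since $z=v-(1-\vartheta)w$, this and \eqref{boot} give $\beta|Z|\le C_A$. We drop the index $j$ and set
$$
f:=\Phi^{\frac12}v,\qquad p:=-\frac{\Phi_x}{2\Phi}=\frac j2(s+\beta z).
$$
It follows from \eqref{Z} and \eqref{v} that
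\begin{equation}
\frac12E'=-j\int qf^2\,dx+\frac12\int(j\omega_t-j\beta'Z-g_x)f^2\,dx+H-\int_J\Phi v{\cal R}\,dx,
\label{id}
\end{equation}
where
\begin{align*}
q&:=(s+\beta z)\left(\frac v3+\frac g2\right)-\frac\beta4(u^2-w^2),\\
H&:=-\int\Phi v(v_{xx}+v_{xxxx})\,dx+\frac{j\beta}2\int(z_x+z_{xxx})f^2\,dx.
\end{align*}
By \eqref{sig}, the second term on the right of \eqref{id} is at most $(CK^{-1}+o(1))D$. We estimate the other three terms in turn.
\vspace{3pt}

{\it The transport term.} On $J$ we have $s-\beta w=o(1)b$ and $0\le g\le w$, so that
$$
q=\frac\beta{12}\left[(u+g)^2+3w^2-g^2\right]+(s-\beta w)\frac{2u+g}6\ge\left(\frac16-o(1)\right)sw.
$$
Outside $J$ we have $g=w$ and $z=v$, so that
$$
q=\frac{sw}2+\frac{sv}3+\frac{\beta v^2}{12}\ge\frac{sw}2-\frac{s^2}{3\beta}.
$$
Here $s\le(1+o(1))\beta w$ for $|x|\le\sqrt m$, while $s\le2$ for $|x|\ge\sqrt m$. Therefore
\begin{equation}
q\ge\frac18sw-|v|\,{\bf 1}_{\{|x|\ge\sqrt m\}}.
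\label{q}
\end{equation}

{\it The higher order terms.} Set $P:=\sigma+\beta|v|$ and $G:=P|f_x|+P^2|f|$. We have $\Phi^{1/2}v_x=f_x+pf$, and hence
\begin{equation}
v_xf=v(f_x+pf).
\label{vf}
\end{equation}
Together with \eqref{sig} this gives $|p|\le CP$ and $|p_xf|\le CG$. Consequently
$$
\Phi^{\frac12}v_{xx}=f_{xx}+O(G),\qquad\Phi^{-\frac12}(\Phi v)_{xx}=f_{xx}+O(G).
$$
In the second integral of $H$, the part $-(1-\vartheta)w$ of $z$ contributes at most $C\int\sigma^4f^2dx$. For the part $v$ we have
$$
\beta\int(v+v_{xx})_xf^2\,dx=-2\int\beta vf_x\,(f+\Phi^{\frac12}v_{xx})\,dx.
$$
Also $\int\Phi vv_{xxxx}\,dx=\int(\Phi v)_{xx}v_{xx}\,dx$. It follows that
\begin{equation}
H\le-\frac12\int f_{xx}^2\,dx+C\int G^2\,dx.
\label{H}
\end{equation}

Since $1/\sigma$ is Lipschitz by \eqref{sig}, we can divide $(-\infty,0]$ into intervals $\Delta$ on each of which $\sigma$ is comparable to $|\Delta|^{-1}$. By \eqref{boot} and $be^{-\omega}\le C\sigma$, the mean of $(P/\sigma)^2$ over $\Delta$ is at most $CA$. Rescale $\Delta$ to unit length, multiplying $P$, $p$ and $\beta v$ by $|\Delta|$. Then $\|P\|_{L^2}\le C_A$. By \eqref{vf} we have $(vf)_x=2vf_x+pvf$, so that
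$$
\|Pf\|_{L^\infty}\le C\int(P|f_x|+P^2|f|)\,dx\le C_A\|f\|_{C^1},\qquad\|G\|_{L^2}\le C_A\|f\|_{C^1}
$$
on the unit interval. We interpolate the $C^1$ norm between $\|f_{xx}\|_{L^2}$ and $\|f\|_{L^2}$, scale back and sum over $\Delta$. The same interpolation applies to the last term of \eqref{q}, because \eqref{boot} gives $\int_{|x|\ge\sqrt m}v^2dx\le1$. Thus \eqref{H} yields
\begin{equation}
H+j\int_{|x|\ge\sqrt m}|v|f^2\,dx\le C_A\int\sigma^4f^2\,dx=C_A\epsilon^3D.
\label{H2}
\end{equation}

{\it The source term.} On $J$ we have $\Phi\le C_A$. For small $\epsilon$, \eqref{R} and the Young inequality give
\begin{equation}
\int_J\Phi|v{\cal R}|\,dx\le\frac D{100}+\frac{Cbm^3}{K^2}\int_J\vartheta^2\Phi\,dx+m^3.
\label{S1}
\end{equation}
Let $x_0:=-K/b$. On $J$ we have $-\Phi_x=jb(\vartheta+v/m+o(1))\Phi$. Multiply this by $\vartheta$ and integrate. Since $\vartheta_x\le0$, we obtain
\begin{equation}
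b\int_J\vartheta^2\Phi\,dx\le2\Phi(x_0)+\frac b{m^2}\int_Jf^2\,dx+1\le2\Phi(x_0)+\frac{CD}{m^3}+1.
\label{S2}
\end{equation}
For $x\le x_0$ we have $z=v$, and so
\begin{equation}
\left|e^{-j\beta Z(x)/2}-1\right|\le\beta\int_{-\infty}^xe^{-j\omega/2}|f|\,dx'.
\label{y}
\end{equation}
By \eqref{om} and the Schwarz inequality this implies
$$
\Phi(x_0)\le C_K+2\beta^2D\int_{-\infty}^{x_0}\frac{e^{\omega(x_0)-\omega}}{sw}\,dx\le C_K+\frac{CD}{m^3}.
$$
Hence the left side of \eqref{S1} is at most $(\frac1{100}+CK^{-2})D+C_Km^3$. Inserting this, \eqref{q} and \eqref{H2} in \eqref{id}, we arrive at \eqref{E}.
$\Box$

\begin{lemma}
\label{L:close}
If \eqref{boot} holds on $[0,T']$, where $T'\le T$, then
\begin{equation}
\int e^\omega v^2\,dx\le C_K\frac{m^2}b\qquad\mbox{on}\quad[0,T'].
\label{better}
\end{equation}
\end{lemma}
{\bf Proof.}
We have $E_j(0)=0$, $|m'|\le2m$ and $D_2\ge M_*E_2$. So \eqref{E} gives $E_2\le m^3$. For $r\ge1$ we have $\Phi_1\le C_Am^{-5}\Phi_2$, and for $r\le1$ we have $sw\ge bm/8$. Hence $D_1\ge bm(E_1-1)/8$, and \eqref{E} gives $E_1\le C_Km^2/b$.

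By \eqref{om}, the right side of \eqref{y} with $j=1$ is now at most $C_K(e^{-b|x|/2}+bm^{-5})^{1/2}$. Thus there is $R\ge K$, depending only on $K$, such that $e^{-\beta Z}\ge1/4$ for $x\le-R/b$, and
\begin{equation}
\int_{-\infty}^{-R/b}e^\omega z^2\,dx\le C_K\frac{m^2}b.
\label{tail}
\end{equation}

It remains to bound $n:=b^{1/2}m^{-1}\|z\|_{L^2(-\infty,0)}$. By \eqref{om} and \eqref{tail},
$$
\int(1+b|x|)|z|\,dx\le C_K(1+n)\frac mb.
$$
Since $w\le m+|x|$, the quantities
$$
Y_1:=\frac b{2m^2}\int(u^2-w^2)\,dx,\qquad Y_2:=\frac{b^2}m\int Z\,dx
$$
satisfy
\begin{equation}
|Y_1-\tfrac12n^2|+|Y_2|\le C_K(1+n).
\label{Y}
\end{equation}
Both $u$ and $w$ obey the identity
$$
(\tfrac12u^2)_t+(\tfrac13u^3+uu_x+uu_{xxx}-u_xu_{xx})_x=u_x^2-u_{xx}^2.
$$
At $x=0$ the flux vanishes for $u$ and equals $m^3/3+O(m)$ for $w$. Therefore
\begin{align*}
\frac12\frac d{dt}\int(u^2-w^2)\,dx
&\le Cm^3+\int(z_x^2-z_{xx}^2)\,dx+2\int(w_xz_x-w_{xx}z_{xx})\,dx\\
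&\le Cm^3+C\int(z^2+|z|)\,dx\le Cm^3.
\end{align*}
Here we integrated by parts, used \eqref{w}, estimated $\|z_x\|_2$ and $|z_x(0)|$ by interpolation, and finally used $n\le C_A$. By \eqref{Z},
$$
\frac d{dt}\int Z\,dx=-\frac12\int(u^2-w^2)\,dx+O(m).
$$
Since $|Y_1|+|Y_2|\le C_A$, we deduce from \eqref{Y} that $Y:=Y_1+Y_2$ satisfies
$$
Y'\le bm(C-Y_1)\le bm\left(C_K-\tfrac12Y\right).
$$
As $n(0)\le C_K$, we get $Y\le C_K$, and then $n\le C_K$. Together with \eqref{tail} this is \eqref{better}.
$\Box$\vspace{5pt}

\noindent
{\bf Proof of Theorem~\ref{T:shock}.}
Take $A$ larger than twice the constant in \eqref{better}. The left side of \eqref{boot} is continuous in $t$ and vanishes at $t=0$. By Lemma~\ref{L:close}, \eqref{boot} holds on $[0,T]$. Choose $R_*\ge K+1$ with $Ae^{-(R_*-1)/2}\le1/16$. For large $M_*$, \eqref{om} and \eqref{boot} show that $|z|\le m/4$ at some point of $[-R_*/b,-(R_*-1)/b]$. At that point $u\ge m/2$. Replacing $R_*$ by $R_*/\epsilon$, we obtain the theorem.
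$\Box$

\section{Proof of Theorem~\ref{T:main}}
We first construct the incoming flow on the time interval $-T\le t\le-1$, where $T\ge2$. We write $\tau:=-t$ and
$$
\Lambda(y,\tau):=\log\left(1+\frac T{\tau+|y|}\right).
$$
The notation of Section~3 is no longer in force. All constants are independent of $T$.

Let $\HH:=L^2(\R,(1+|y|)^{1/2}dy)$ and $D:=-i\partial_y$. For a function $a$ of $\xi$, let $[a]$ be the sum of $\sup|a|$ and the total variation of $a$. The Hilbert transform is bounded on $\HH$, since the weight is of class $A_2$ (see \cite{HMW}). Hence the Fourier projections onto half-lines are uniformly bounded on $\HH$. This and the embedding $H^{1/4}\subset L^4$ give
\begin{equation}
\|a(D)f\|_\HH\le C[a]\,\|f\|_\HH,\qquad\|\hat f\|_{L^4}\le C\|f\|_\HH.
\label{mult}
\end{equation}
We also use the following elementary bound of the inverse Fourier transform:
\begin{equation}
|\check a(y)|\le C\,\frac{[a]+\mu\|a\|_{L^1}}{\mu+|y|},\qquad\mu>0.
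\label{check}
\end{equation}

Set $P_R:={\bf 1}_{\{|D|\ge R\}}$ and $N_\tau(f):=\tau^{1/4}\|e^{\gamma\tau|D|}f\|_\HH$. For measurable functions $f(y,\tau)$ whose Fourier transform in $y$ is supported in $I$, define Banach spaces $\B$ and $\A$ by
\begin{align*}
\|f\|_\B&:=\sup_{1\le\tau\le T}\,\sup_{R\ge0}\,(1+\tau R)N_\tau(P_Rf(\tau)),\\
\|f\|_\A&:=\sup_{1\le\tau\le T}\left(\|f(\tau)\|_\infty+T^{-1}\|f(\tau)\|_2\right)+\|f_y\|_\B.
\end{align*}
Applying \eqref{mult} and the H\"older inequality on $\{\tau|\xi|<1\}$ and on the dyadic shells of $\tau|\xi|$, we find
\begin{equation}
\|e^{\gamma\tau|\xi|}\hat f(\tau)\|_{L^1}\le C\tau^{-1}\|f\|_\B,\qquad\|f\|_\A\le C\|f\|_\B.
\label{wiener}
\end{equation}
A general function is written as $f=\sum f_ne^{inky}$ with $\hat f_n(\xi)={\bf 1}_I(\xi)\hat f(nk+\xi)$. Set
$$
\|f\|_{X^l}:=\sum_n(1+|n|)^l\|f_n\|_\A,\qquad\|f\|_Y:=\|f\|_{X^0}+\|f_0\|_\B.
$$
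Then $\partial_y$ maps $X^{l+1}$ to $X^l$ and $X^1$ to $Y$, and the norm of $X^l$ controls $l$ derivatives in $L^\infty$. We call a function on $I$ {\it admissible} if it is Lipschitz on $[-\xi_0,\xi_0]$ and on both components of the complement.

\begin{lemma}
\label{L:alg}
{\rm(a)} We have $\sum_n\|(fg)_n\|_\B\le C\|f\|_\A\|g\|_\B$ and $\|fg\|_{X^l}\le C_l\|f\|_{X^l}\|g\|_{X^l}$.

\noindent
{\rm(b)} The operator $a(D)$ is bounded on $\B$ if $[a]<\infty$, and on $\A$ if $a$ is admissible. If $a(\cdot,d)$ is admissible for $d\in\R$ and $|a|+|\partial_\xi a|\le h(d)e^{\gamma|\xi|d}$, then
$$
\left\|\int_1^Ta(D,s-\tau)f(s)\,ds\right\|_\A\le C\|f\|_\A\int_\R(1+|d|)^3h(d)\,{\rm d}d.
$$
\end{lemma}
{\bf Proof.}
Let $\hat f$ and $\hat g$ be supported in $I$. Then
$$
e^{\gamma\tau|D|}(fg)=\frac1{2\pi}\int\hat f(\eta)e^{i\eta y}a_\eta(D)e^{\gamma\tau|D|}g\,d\eta,\qquad a_\eta(\xi):=e^{\gamma\tau(|\xi+\eta|-|\xi|)}.
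$$
Since $a_\eta$ is monotone, $[a_\eta]\le Ce^{\gamma\tau|\eta|}$ and $[a_\eta-1]\le C\tau|\eta|e^{\gamma\tau|\eta|}$. By \eqref{mult} and \eqref{wiener}, these bounds give, respectively,
\begin{equation}
N_\tau(fg)\le C\|e^{\gamma\tau|\eta|}\hat f\|_{L^1}N_\tau(g),\qquad N_\tau(fg)\le C\|f\|_\A N_\tau(g).
\label{prod}
\end{equation}
For $R\ge1/\tau$ we have $P_{2R}(fg)=P_{2R}\{fP_Rg+(P_Rf)(g-P_Rg)\}$. Hence
$$
N_\tau(P_{2R}(fg))\le C\|f\|_\A N_\tau(P_Rg)+\frac C{\tau R}\|g\|_\B N_\tau(P_Rf_y)\le\frac{C\|f\|_\A\|g\|_\B}{1+\tau R}.
$$
For $R<1/\tau$ the last bound follows directly from \eqref{prod}.

Only the components $n=0,\pm1$ of $fg$ are nonzero. On $I$ we have $|\xi|\le|\xi\pm k|$, and $e^{\gamma\tau(|\xi|-|\xi\pm k|)}$ is monotone. This proves the first inequality in (a). If $f$, $g\in\A$, we apply it to $(fg)_y$. It follows that $\partial_y(fg)_0$ and $(fg)_{\pm1}$ belong to $\B$. Subtracting the latter two components from $fg$, we bound $(fg)_0$ in $L^\infty$ and $L^2$. Thus $\|(fg)_n\|_\A\le C\|f\|_\A\|g\|_\A$, and summation gives the second inequality in (a).

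For (b), let $d=s-\tau$. Then $[ae^{-\gamma|\xi|d}]\le C(1+|d|)h(d)$ and $\tau/s\le1+|d|$, which gives the bound in $\B$ of the derivative. The bounds in $L^\infty$ and $L^2$ follow from \eqref{wiener} and
$$
|a(\xi,d)-a(0,d)|\le Ch(d)|\xi|e^{\gamma|\xi|s}.
$$
The statements on $a(D)$ are proved in the same way.
$\Box$\vspace{5pt}

Next we solve the linearized equation in the form
\begin{equation}
z_t={\cal L}z+F,\qquad z=\psi_t+v-\psi U'.
\label{lin}
\end{equation}
Set $\|(\psi,v)\|:=\|\psi_y\|_\A+\|\psi_{yt}\|_\B+\|v\|_{X^4}$.

\begin{lemma}
\label{L:lin}
For any real $F\in Y$ there exists a real solution $(\psi,v)$ of \eqref{lin}, depending linearly on $F$, such that
$$
\|(\psi,v)\|\le C\|F\|_Y,\qquad|\psi_t|\le C\|F\|_Y(1+\Lambda).
$$
\end{lemma}
{\bf Proof.}
Let $\|F\|_Y=1$. It suffices to find a complex solution and take its real part. We identify $z$ with the sequence $(\hat z_n(\xi))$. Let $\Pi(\xi)$ be the spectral projection of $L(\xi)$ for $\lambda_\pm$ if $|\xi|\le\xi_0$, and for $\{{\rm Re}\,\lambda>\gamma|\xi|\}$ otherwise.
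\vspace{3pt}

{\it The noncritical part.} By Lemma~\ref{L:spec}, $\Pi$ is analytic on each of the three intervals, with values in the bounded operators from $\ell^2$ to any $h^l$. We represent $e^{dL}$ by Dunford integrals over contours which are locally independent of $\xi$. By compactness there is $\nu>0$ such that, for $i=0,1$,
\begin{align*}
\|\partial_\xi^i(e^{dL}(1-\Pi))\|_{\ell^2\to h^3}&\le Cd^{-\frac34}e^{\gamma|\xi|d-\nu d}&&(d>0),\\
\|\partial_\xi^i(e^{dL}\Pi)\|_{\ell^2\to h^6}&\le Ce^{\gamma|\xi|d-\nu|d|}&&(d<0,\ |\xi|>\xi_0).
\end{align*}
Define
\begin{align*}
z^{\rm s}(\tau)&:=\int_\tau^Te^{(s-\tau)L}(1-\Pi)F(s)\,ds,\\
z^{\rm u}(\tau)&:=-{\bf 1}_{\{|\xi|>\xi_0\}}\int_1^\tau e^{(s-\tau)L}\Pi F(s)\,ds.
\end{align*}
Lemma~\ref{L:alg}~(b), applied to each matrix entry, gives $\|z^{\rm s}\|_{X^1}+\|z^{\rm u}\|_{X^4}\le C$. Hence $\tilde F:=(1-\Pi)F-(Uz^{\rm s})_y$ is bounded in $X^0$, and
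$$
z_n^{\rm s}(\tau)=\int_\tau^Te^{(s-\tau)\lambda_0(nk+D)}\tilde F_n(s)\,ds.
$$
For $|n|\ge2$ we apply Lemma~\ref{L:alg}~(b) with $h(d)=Ce^{-cn^4|d|}$, and obtain $\|z^{\rm s}\|_{X^4}\le C$.
\vspace{3pt}

{\it The critical part.} Let $|\xi|\le\xi_0$; the functions introduced below have Fourier support in this interval. Set $e_2(\xi):=\Pi(\xi)1$ and $e_1(\xi):=L(\xi)e_2(\xi)$, where $1$ denotes the sequence $(\delta_{n0})$. By \eqref{Jordan}, $e_2(0)=1$ and $e_1(0)=-U'$. We may assume that $\xi_0$ is so small that $e_1$, $e_2$ form a basis of the range of $\Pi$. Write $\Pi F=\hat f_1e_1+\hat f_2e_2$. The mean value annihilates the range of $L(0)$, so at $\xi=0$ the functional giving $\hat f_2$ is the mean value. Since $F_0\in\B$, Lemma~\ref{L:alg} yields
\begin{equation}
\|f_1\|_\A+\|f_2\|_\B\le C.
\label{f}
\end{equation}

The function $z^{\rm c}=\hat\psi e_1+\hat qe_2$ solves $z^{\rm c}_t=Lz^{\rm c}+\Pi F$ if
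\begin{equation}
\hat\psi_t=(\lambda_++\lambda_-)\hat\psi+\hat q+\hat f_1,\qquad\hat q_t=-\lambda_+\lambda_-\hat\psi+\hat f_2.
\label{sys}
\end{equation}
Set $\hat g_\pm:=\pm i\xi(\lambda_\pm\hat f_1+\hat f_2)/(\lambda_+-\lambda_-)$. Then $\|g_\pm\|_\B\le C$ by \eqref{f}. A solution of \eqref{sys} is given by
\begin{gather*}
i\xi\hat\psi=\hat\kappa_++\hat\kappa_-,\qquad i\xi\hat q=-\lambda_-\hat\kappa_+-\lambda_+\hat\kappa_-,\\
\hat\kappa_-(\tau):=\int_\tau^Te^{\lambda_-(s-\tau)}\hat g_-(s)\,ds,\\
\hat\kappa_+(\tau):=-\int_1^\tau e^{-\lambda_+(\tau-s)}\hat g_+(s)\,ds-\int_1^Te^{\lambda_-s-\lambda_+\tau}\hat g_-(s)\,ds.
\end{gather*}
The last integral plays the role of the reflected term in the Dirichlet Green function of a half-plane. It makes the coefficient of $\hat f_2$ in $\hat\psi$ bounded near $\xi=0$, so that $\psi(\tau)\in L^2$.

Let $a$ be one of the three kernels multiplied by $e^{\gamma|\xi|(\tau-s)}$. By Lemma~\ref{L:spec}~(b), with $d=|\tau-s|$ or $d=\tau+s$,
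\begin{equation}
|a|\le e^{-c|\xi|d},\qquad|\partial_\xi a|\le Cde^{-c|\xi|d}.
\label{a}
\end{equation}
Hence $[\xi a{\bf 1}_{\{R\le|\xi|<2R\}}]\le CRe^{-cR|\tau-s|/2}$ and $[\xi a{\bf 1}_{\{\tau|\xi|<1\}}]\le C/(\tau+s)$. For $R\ge1/\tau$ we have
$$
\int_1^T\left(\frac\tau s\right)^{\frac14}\frac{Re^{-cR|\tau-s|/2}}{1+sR}\,ds\le\frac C{\tau R},\qquad
\int_1^T\left(\frac\tau s\right)^{\frac14}\frac{ds}{\tau+s}\le C.
$$
Summing over dyadic shells, we obtain $\|\partial_y\kappa_\pm\|_\B\le C$, and so
\begin{equation}
\|\psi_{yy}\|_\B+\|q_y\|_\B\le C.
\label{second}
\end{equation}

For $s>\tau$ the two kernels in $\hat\kappa_++\hat\kappa_-$ add up to $O(\tau|\xi|)$. By \eqref{mult} we have $\|e^{\gamma|\xi|s}\hat g_\pm(s)\|_{L^4}\le Cs^{-1/4}$. Therefore the H\"older inequality gives
$$
\|\psi_y(\tau)\|_\infty\le C\int_1^\tau\tau^{-\frac34}s^{-\frac14}\,ds+C\int_\tau^T\tau s^{-2}\,ds\le C.
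$$
Clearly $\|\psi_y(\tau)\|_2\le CT$, and thus $\|\psi_y\|_\A\le C$. The trace $\lambda_++\lambda_-$ is analytic on $[-\xi_0,\xi_0]$ and vanishes at $0$. So \eqref{f} and \eqref{sys} give $\|\psi_t-q\|_\A\le C$, and then $\|\psi_{yt}\|_\B\le C$. For $z:=z^{\rm s}+z^{\rm u}+z^{\rm c}$, the function $v$ in \eqref{lin} is
\begin{equation}
v=z^{\rm s}+z^{\rm u}-(\psi_t-q)+(e_1(\xi)-e_1(0))\hat\psi+(e_2(\xi)-e_2(0))\hat q.
\label{vdef}
\end{equation}
The components of the last two terms arise from $\psi_y$ and $q_y$ by admissible multipliers which decay rapidly in $n$. Hence $\|v\|_{X^4}\le C$.

It remains to estimate $q$. Let $\mu:=\max\{\tau,s\}$. By \eqref{a}, $q(\tau)$ is a sum of integrals in $s$ of terms $\tilde a(D)e^{\gamma s|D|}g_\pm(s)$ with $[\tilde a]+\mu\|\tilde a\|_{L^1}\le C$. By \eqref{check} and the Schwarz inequality, such a term is bounded at the point $y$ by
$$
Cs^{-\frac14}\left(\int_\R\frac{(1+|y'|)^{-1/2}}{(\mu+|y-y'|)^2}\,dy'\right)^{\frac12}\le Cs^{-\frac14}\mu^{-\frac12}(\mu+|y|)^{-\frac14}.
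$$
The integral of this over $s\le\tau+|y|$ is bounded, and the remaining part is at most $C\Lambda$. This gives the estimate of $\psi_t$.
$\Box$

\begin{lemma}
\label{L:hom}
Equation \eqref{lin} with $F=0$ has a real solution $(\psi^0,v^0)$ such that
$$
\|(\psi^0,v^0)\|\le C,\qquad\left|\psi^0_t-\frac\Lambda{\pi c_*}\right|\le C.
$$
\end{lemma}
{\bf Proof.}
The functions
$$
\hat q:={\bf 1}_{\{|\xi|\le\xi_0\}}\int_\tau^{\tau+T}e^{-\lambda_+s}\,ds,\qquad\hat\psi:=-\frac{\hat q}{\lambda_-}
$$
solve \eqref{sys} with $f_1=f_2=0$. Although $\hat\psi$ is singular at $\xi=0$, it determines $\psi_y$, $\psi_t\in L^2$. Thus it determines $\psi$ up to a constant, which does not affect \eqref{lin} because ${\cal L}U'=0$. Define $v$ by \eqref{vdef} with $z^{\rm s}=z^{\rm u}=0$.

Let $a$ be the Fourier transform of $P_Re^{\gamma\tau|D|}q_y$ or of $P_Re^{\gamma\tau|D|}\psi_{yy}$. Then $[a]+\tau\|a\|_{L^1}\le Ce^{-c\tau R}$, and \eqref{check} gives \eqref{second}. Furthermore,
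$$
\|{\bf 1}_{\{|\xi|\le\xi_0\}}e^{-\lambda_+s}-e^{-c_*|\xi|s}\|_{L^1}\le Cs^{-2},\qquad
-\frac{i\xi}{\lambda_-}=\frac{i\,{\rm sgn}\,\xi}{c_*}+O(\xi).
$$
Consequently
\begin{align*}
q&=\frac1\pi\int_\tau^{\tau+T}\frac{c_*s}{c_*^2s^2+y^2}\,ds+O(1)=\frac\Lambda{\pi c_*}+O(1),\\
\psi_y&=-\frac1{\pi c_*}\int_\tau^{\tau+T}\frac y{c_*^2s^2+y^2}\,ds+O(1)=O(1).
\end{align*}
The bounds of $\|\psi_y\|_\A$, $\|\psi_t-q\|_\A$ and $\|v\|_{X^4}$ follow as in Lemma~\ref{L:lin}. We take the real part of $(\psi,v)$.
$\Box$

\begin{lemma}
\label{L:flow}
There exist positive constants $c_0$ and $C_0$ with the following property. For any $T\ge2$, the equation in \eqref{KS} has a bounded solution $w$ in $\R\times[-1,T]$ such that
\begin{gather*}
w\ge-C_0,\qquad|\partial_x^jw|\le1\quad(j=1,\dots,4),\\
|w|\le C_0\quad\mbox{for}\quad t\le0,\qquad w(0,T)\ge c_0\log T-C_0.
\end{gather*}
\end{lemma}
{\bf Proof.}
We work on $[-T,-1]$ as before, and look for $w$ in the form
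$$
w(y+\psi(y,t),t)=W(y,t):=U(y)+v(y,t)+\psi_t(y,t).
$$
With ${\cal D}:=(1+\psi_y)^{-1}\partial_y$, the equation becomes $W_t+(U+v){\cal D}W+{\cal D}^2W+{\cal D}^4W=0$, that is,
\begin{equation}
W_t+\partial_y\frac Q{1+\psi_y}+\frac{Q\psi_{yy}}{(1+\psi_y)^2}+\frac{(U+v)\psi_{yt}}{1+\psi_y}=0,
\label{Lag}
\end{equation}
where
$$
Q:=\frac12(U+v)^2+(1+{\cal D}^2)\frac{U'+v_y+\psi_{yt}}{1+\psi_y}.
$$
Expand the last three terms of \eqref{Lag} in powers of $V:=(\psi_y,\psi_{yt},v)$, and let $-F(V)$ be the sum of the terms of degree at least two. Since $U$ is a steady state and the first variation of $w$ is $z=\psi_t+v-\psi U'$, equation \eqref{Lag} is exactly \eqref{lin} with $F=F(V)$.

We regard $F$ as a function of an arbitrary small $V\in\A\times\B\times X^4$. Multiplication by $U$ and its derivatives is bounded on each $X^l$, and $Q$ contains at most three derivatives of $v$. By Lemma~\ref{L:alg}~(a), the nonlinear part of $Q/(1+\psi_y)$ is a convergent power series in $X^1$, so its derivative is one in $Y$. The last two terms of \eqref{Lag} have a factor $\psi_{yy}$ or $\psi_{yt}$ in $\B$, so they are also power series in $Y$. Hence, for small $V$ and $\tilde V$,
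$$
\|F(V)-F(\tilde V)\|_Y\le C(\|V\|+\|\tilde V\|)\|V-\tilde V\|,\qquad F(0)=0.
$$

Let $SF$ and $V^0$ be the triples given by Lemmas~\ref{L:lin} and \ref{L:hom}. For small $\delta>0$, independent of $T$, the equation $V=\delta V^0+SF(V)$ has a solution with $\|V\|\le C\delta$ and $\|F(V)\|_Y\le C\delta^2$. Let $\psi$ be the sum of $\delta\psi^0$ and the function given by Lemma~\ref{L:lin} for $F(V)$. Then $(\psi,v)$ solves \eqref{Lag}, and
$$
\left|W-\frac{\delta\Lambda}{\pi c_*}\right|\le C\delta^2\Lambda+C,\qquad|\psi_y|+\sum_{j=1}^4|{\cal D}^jW-U^{(j)}|\le C\delta.
$$
Fix $\delta$ sufficiently small. Then $w$ is well defined, $|\partial_x^jw|\le1$ for $j=1,\dots,4$, and $c_0\Lambda-C\le W\le C(1+\Lambda)$ for some $c_0>0$. The function $w$ is a bounded strong solution, and so it is the mild solution of Lemma~\ref{L:exist}. Finally, $\Lambda\le\log3$ for $\tau\ge T-1$, and $\Lambda(0,1)\ge\log T$. We replace $T$ by $T+2$ and translate in $x$ and $t$.
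$\Box$

\begin{lemma}
\label{L:block}
There exist positive constants $c_1$, $c_2$ and $M_j$ $(j=0,1,\dots)$ with the following property. For any $T\ge2$ there are an odd function $\varphi_T$ with $\|\varphi_T^{(j)}\|_\infty\le M_j$ for all $j$, a number $\ell_T\ge1$ and an open interval $J_T\ni T$ such that, if
\begin{equation}
\|\varphi\|_\infty\le M_0,\qquad\sup_{|x|\le\ell_T}|\varphi(x)-\varphi_T(x)|<\ell_T^{-1},
\label{near}
\end{equation}
then the solution of \eqref{KS} has property \eqref{main} for all $t\in J_T$.
\end{lemma}
{\bf Proof.}
Let $w$ be as in Lemma~\ref{L:flow} and $a:=M_*+C_0$. The solution $\tilde w(x,t):=a+w(x-a(t-T),t)$ satisfies \eqref{w}, and
$$
M_*\le\tilde w(0,0)\le M_*+2C_0,\qquad\tilde w(0,T)\ge c_0\log T.
$$
By parabolic smoothing on $[-1,0]$, every derivative of $\tilde w(\cdot,0)$ is bounded independently of $T$. Let $\varphi_T$ be the initial function which Theorem~\ref{T:shock} associates with $\tilde w$. Its derivatives obey bounds $M_j$ independent of $T$. Its solution $u$ satisfies
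$$
u(x_T,T)-u(0,T)\ge\frac{c_0}2\log T
$$
for some $x_T\in[-R_*(c_0\log T)^{-1/3},0)$. Set $c_1:=2R_*c_0^{-1/3}$ and $c_2:=c_0/4$. The assertion follows from the continuity of $u$ and from \eqref{local} with $\omega=-|x|$.
$\Box$\vspace{5pt}

\noindent
{\bf Proof of Theorem~\ref{T:main}.}
Choose $T_1,T_2,\dots$ so that the intervals $J_{T_i}$ cover $[2,\infty)$. Let $\chi_i$ be smooth functions with $0\le\chi_i\le1$, equal to $1$ for $|x|\le\ell_{T_i}$ and to $0$ for $|x|\ge\ell_{T_i}+1$, whose derivatives are bounded independently of $i$. Set
$$
\varphi(x):=\sum_i(\chi_i\varphi_{T_i})(x-a_i),
$$
where the points $a_i$ are chosen so that the supports are disjoint. Then $\varphi\in BC^\infty(\R)$, and $\varphi(\cdot+a_i)$ satisfies \eqref{near} with $T=T_i$. By Lemma~\ref{L:block} and translation invariance, \eqref{main} holds for all $t\ge2$.
$\Box$

\section{Applications}
Lemma~\ref{L:block} restricts the initial function only on a bounded interval, apart from its supremum norm. We draw two consequences from this.

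\subsection{Generic initial functions}
Let $M\ge M_0$, and let ${\cal X}_M$ be the set of continuous functions on $\R$ with $\|\varphi\|_\infty\le M$. We give it the topology of locally uniform convergence, which is completely metrizable.

\begin{theorem}
There exists a dense $G_\delta$ subset of ${\cal X}_M$ such that, for any $\varphi$ in this subset, the solution of \eqref{KS} has property \eqref{main} for all $t\ge2$.
\end{theorem}
{\bf Proof.}
After enlarging $\ell_T$, Lemma~\ref{L:block} holds with $M_0$ replaced by $M$ in \eqref{near}. Let $T_i$ be as in the proof of Theorem~\ref{T:main}. Let ${\cal O}_i$ be the set of $\varphi\in{\cal X}_M$ of which some translate satisfies this version of \eqref{near} with $T=T_i$. This set is open. It is dense, since any $\varphi\in{\cal X}_M$ can be modified arbitrarily far from the origin so as to belong to it. By the Baire theorem, $\bigcap_i{\cal O}_i$ is the required set.
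$\Box$

\subsection{Periodic initial functions}
For each $L$, the gradient of an $L$-periodic solution is bounded for all $t\ge1$ (see \cite{CEES1} and \cite{CEES2}). The next theorem shows that this bound cannot be independent of $L$, even for odd initial functions with uniformly bounded derivatives and after any fixed waiting time.

\begin{theorem}
There exist positive constants $c$ and $M_j'$ $(j=0,1,\dots)$ with the following property. For any $T\ge2$ and all sufficiently large $L$, there is an odd $L$-periodic function $\varphi$ with $\|\varphi^{(j)}\|_\infty\le M_j'$ for all $j$ such that the solution of \eqref{KS} satisfies
$$
\|u_x(T)\|_\infty\ge c(\log T)^{\frac43}.
$$
\end{theorem}
{\bf Proof.}
Let $L>2\ell_T+2$. Multiply $\varphi_T$ by an even cut-off function as in the proof of Theorem~\ref{T:main}, and extend the product with period $L$. The resulting function is odd and satisfies \eqref{near}. Lemma~\ref{L:block} gives the assertion with $c=c_2/c_1$.
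$\Box$

\end{document}
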